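\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}{Definition}

\newcommand{\FP}{\textup{FP}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hC}{\widehat{C}}
\newcommand{\hH}{\widehat{H}}

\begin{document}

\title{A normal subgroup of type $\FP_\infty$ in a hyperbolic group has hyperbolic quotient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rips proved that every finitely presented group is the quotient of a hyperbolic group by a finitely generated normal subgroup. We prove that if the normal subgroup is of type $\FP_\infty$, then the quotient is hyperbolic. Mosher had shown this for normal subgroups that are themselves hyperbolic. We also extend the fibred cones of Thurston and Fried to all hyperbolic groups: each component of the homological invariant $\Sigma^\infty$ is an open convex rational polyhedral cone.

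\medskip\noindent
\textbf{2020 Mathematics Subject Classification:} 20F67, 20J05.
\end{abstract}

\maketitle

\section{Introduction}

A subgroup of a hyperbolic group \cite{Gromov} can be very far from hyperbolic. The standard examples arise as kernels, and the first of them appeared in \cite{Rips}.

\begin{thm}[Rips]\label{rips}
For every finitely presented group $Q$ there is an exact sequence $1\to N\to G\to Q\to 1$ with $G$ hyperbolic and $N$ finitely generated.
\end{thm}

Kernels with better finiteness properties were harder to find. Brady \cite{Brady} constructed a map from a hyperbolic group onto $\Z$ whose kernel is finitely presented but not of type $\FP_3$. Lodha \cite{Lodha} obtained such a map without branched coverings. Llosa Isenrich and Py \cite{LP1} found kernels of type $F_n$ but not $F_{n+1}$ for every $n$. Italiano, Martelli and Migliorini \cite{IMM} found a kernel that has a finite classifying space and is still not hyperbolic. For more recent examples see \cite{FLS,IMN,Martelli}.

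Now that such kernels are known to exist, two questions arise. If the kernel has all the finiteness properties of a hyperbolic group, what can the quotient be? And which maps from a given hyperbolic group to $\Z$ have such a kernel?

The first question has been answered when the kernel is hyperbolic \cite{Mosher}.

\begin{thm}[Mosher]
If $N$ is a non-elementary hyperbolic normal subgroup of a hyperbolic group $G$, then $G/N$ is hyperbolic.
\end{thm}

The proof uses the Gromov boundary of $N$, as do the versions for metric bundles and commensurated subgroups in \cite{MS,LMM}. It therefore says nothing about the kernels above. In the opposite direction, for every $n$ there is a hyperbolic group that maps onto $\Z^2$ with kernel of type $F_n$ \cite{LP2}. Our first theorem shows that this cannot happen for $n=\infty$.

Recall that $N\le G$ is \emph{commensurated} if $N\cap gNg^{-1}$ has finite index in $N$ for all $g\in G$. Fix a finite generating set of $G$. The \emph{coset graph} has vertex set $G/N$, and joins $gN$ to $gsN$ for each $g\in G$ and each generator $s$. It is locally finite when $N$ is commensurated, and it is a Cayley graph of $G/N$ when $N$ is normal.

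\begin{thm}\label{A}
Let $G$ be a hyperbolic group and $R$ a nonzero commutative ring. If $N$ is a commensurated subgroup of $G$ of type $\FP_\infty(R)$, then its coset graph is hyperbolic. In particular, if $N$ is normal, then $G/N$ is a hyperbolic group.
\end{thm}

\begin{cor}\label{corA}
\begin{enumerate}
\item No hyperbolic group maps onto $\Z^2$ with kernel of type $\FP_\infty(R)$.
\item A normal subgroup of type $\FP_\infty(R)$ in a hyperbolic group has solvable membership problem.
\item Let $M$ be a closed aspherical manifold with hyperbolic fundamental group, for instance a closed negatively curved manifold. If $M$ is a fibre bundle over a closed aspherical manifold $B$, then $\pi_1(B)$ is hyperbolic. In particular $M$ does not fibre over a torus of dimension at least two.
\end{enumerate}
\end{cor}

The model for the second question comes from dimension three \cite{Thurston,Fried}.

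\begin{thm}[Thurston, Fried]
Let $M$ be a closed hyperbolic $3$-manifold. The classes in $H^1(M;\R)$ of nonsingular closed $1$-forms make up a finite disjoint union of open convex rational polyhedral cones. Each cone consists of the classes that are positive on the closed orbits of a pseudo-Anosov flow.
\end{thm}

There are extensions to free-by-cyclic groups \cite{DKL,Kielak}, and to certain low-dimensional groups whose group rings embed in skew fields \cite{Kielak}. Martelli \cite{Martelli} asks whether the pseudo-Anosov picture persists for fibred hyperbolic manifolds of higher dimension. We prove that the cones exist for every hyperbolic group. The statement uses the invariant $\Sigma^\infty(G;R)\subset\textup{Hom}(G,\R)$ of Bieri, Neumann, Strebel and Renz \cite{BNS,BR}. A nonzero map $\phi:G\to\Z$ has kernel of type $\FP_\infty(R)$ exactly when both $\phi$ and $-\phi$ lie in this set.

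\begin{thm}\label{B}
Let $G$ be a hyperbolic group and $R$ a nonzero commutative Noetherian ring, such as $\Z$ or a field. For each connected component $\mathcal C$ of $\Sigma^\infty(G;R)$ there are finitely many elements $g_1,\dots,g_s\in G$, with $s\ge1$, such that
$$\mathcal C=\{\phi\in\textup{Hom}(G,\R)\mid \phi(g_1)>0,\dots,\phi(g_s)>0\}.$$
Hence the nonzero maps $G\to\Z$ with kernel of type $\FP_\infty(R)$ are the integral points of a disjoint union of open convex rational polyhedral cones.
\end{thm}

Both proofs study chain maps that are homotopic to the identity and push cells along quasi-geodesics. Such maps, and the geometric series that turns them into contractions, go back to Bieri--Renz \cite{BR} and Sikorav \cite{Sikorav}. In Section 3 we show that a non-hyperbolic quotient yields two such maps with no orbits in common, and that this contradicts finite dimensionality. In Section 4 we find orbits that no such map can avoid. They play the role of Fried's closed orbits, and they are detected by local homology groups modelled on the Conley index \cite{Conley}.

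\section{Preliminaries}

\subsection{Hyperbolic groups}

Throughout, $G$ is a hyperbolic group with word metric $d$. We write $|x|=d(1,x)$ and $(x|y)=\frac12(|x|+|y|-d(x,y))$. The vertices of a geodesic from $1$ to $y$ are denoted $y_0,y_1,\dots$. Fix an integer $\delta\ge1$ such that
\begin{equation}\label{hyp}
(x|z)\ge\min\{(x|y),(y|z)\}-\delta\qquad\text{for all }x,y,z\in G.
\end{equation}
It follows that $d(x_t,y_t)\le4\delta$ for $t\le(x|y)$, and that
\begin{equation}\label{proj}
\min\{t,(x|y)\}-\delta\le(x|y_t)\le\min\{t,(x|y)\}.
\end{equation}

A sequence $(x_j)$ is a \emph{$\lambda$-quasi-geodesic} if $|i-j|/\lambda-\lambda\le d(x_i,x_j)\le\lambda|i-j|$ for all $i,j$. We use the following standard facts \cite{BH,CDP}.
\begin{itemize}
\item[(Q1)] A quasi-geodesic stays uniformly close to any geodesic with the same endpoints, and progresses along it coarsely monotonically.
\item[(Q2)] A sequence that is a quasi-geodesic on all sufficiently long windows of a fixed length is a quasi-geodesic, with uniform constants.
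\item[(Q3)] Consider a concatenation of $\lambda$-quasi-geodesics in which the gaps between consecutive pieces, and the Gromov products at the joints, are at most $M$. If all pieces are long enough in terms of $\lambda$ and $M$, then it is a quasi-geodesic, with constants depending only on $\lambda$ and $M$.
\end{itemize}

Let $X$ be the Rips complex of $G$, whose simplices are the subsets of diameter at most $r$. We fix $r$ so large that $X$ is contractible, and we put $D=\dim X$.

We also need the following criterion \cite[Proposition 5.1]{HM}.

\begin{thm}[Hume, Mackay]\label{cycles}
A connected graph that is not hyperbolic contains arbitrarily long $18$-bi-Lipschitz embedded cycles.
\end{thm}

\subsection{Homological finiteness properties}

A group $N$ is of type $\FP_\infty(R)$ if the trivial module $R$ has a resolution by finitely generated free $RN$-modules. Hyperbolic groups have this property, and so do all groups of type $F_\infty$.

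Each chain complex below has an $R$-basis whose elements are \emph{located} at points of $G$. If $b$ is a free generator of a resolution, then $gb$ is located at $g$. A simplex $\sigma$ of $X$ is located at an arbitrarily chosen vertex $v(\sigma)$. A linear map is \emph{bounded} if, in each degree, the image of a basis element is supported within uniformly bounded distance of that element. An equivariant map is bounded whenever there are finitely many orbits of basis elements in each degree.

\begin{lemma}\label{dim}
Let $N\le G$. Let $\mathcal I$ be a family of subsets of $N$ that is closed under taking subsets, finite unions and right translates. Let $\mathcal M$ be the right $RN$-module of formal sums $\sum a_nn$ with support in $\mathcal I$. Then $H_j(N;\mathcal M)=0$ for $j>D$.
\end{lemma}

\begin{proof}
Let $K\le N$ be finite. As a $K$-module, $\mathcal M$ is induced from the module of sums supported on a transversal for $N/K$. So $K$ has no higher homology with coefficients in $\mathcal M$, even after twisting by a sign. Now apply the equivariant homology spectral sequence \cite[VII.7]{Brown} to the action of $N$ on $X$, which has finite stabilizers.
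\end{proof}

\subsection{Flows and the invariant $\Sigma^\infty$}

In this subsection $R$ is Noetherian and $C=C_*(X;R)$. A \emph{character} is a homomorphism $G\to\R$. A nonzero character $\phi$ lies in $\Sigma^\infty(G;R)$ if $R$ is of type $\FP_\infty$ over the monoid ring $R[\{g\mid\phi(g)\ge0\}]$.

\begin{defn}
A \emph{flow} is a chain map $F=1-\partial H-H\partial$ on $C$, where $H$ is a bounded map of degree one. We do not require equivariance. The flow \emph{raises} $\phi$ if $\phi(v(\tau))\ge\phi(v(\sigma))+1$ whenever $\tau$ is in the support of $F\sigma$. A \emph{track} of $F$ is a sequence of simplices in which each lies in the support of $F$ applied to its predecessor.
\end{defn}

The next lemma restates the criteria of Bieri and Renz \cite{BR}. They work over $\Z$, and their proofs apply over $R$.

\begin{lemma}\label{criterion}
A character lies in $\Sigma^\infty(G;R)$ if and only if some flow raises it.
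\end{lemma}

\begin{proof}
Let $P$ be a resolution of $R$ by finitely generated free $RG$-modules. In both $P$ and $C$, reduced cycles supported in a ball bound in a uniformly larger ball. So there are bounded augmentation-preserving chain maps $u:C\to P$ and $u':P\to C$. For the same reason, every bounded augmentation-preserving endomorphism of $P$ or $C$ is boundedly homotopic to the identity.

If $\phi\in\Sigma^\infty(G;R)$, then \cite{BR} provides an equivariant augmentation-preserving endomorphism $f$ of the $D$-skeleton of $P$ that strictly increases $\phi$. For large $n$, the map $u'f^nu$ is a flow raising $\phi$.

Conversely, let $F$ raise $\phi$. On any given skeleton of $P$, the map $uF^nu'$ increases $\phi$ once $n$ is large. Pushing fillings with its powers shows that, in each degree, reduced cycles supported in $\{\phi\ge0\}$ bound in $\{\phi\ge-c\}$ for a constant $c$. By \cite{BR}, this implies $\phi\in\Sigma^\infty(G;R)$.
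\end{proof}

Suppose that $F$ raises $\psi$. Since $\psi$ is Lipschitz, the locations along any track form a quasi-geodesic, with uniform constants. Let $\hC$ be the \emph{Novikov complex} of $\psi$. It consists of the possibly infinite chains whose support contains, for each $t$, only finitely many simplices $\sigma$ with $\psi(v(\sigma))\le t$. The series
\begin{equation}\label{contraction}
h=\sum_{n\ge0}HF^n
\end{equation}
converges on $\hC$ and satisfies $\partial h+h\partial=1$.

\subsection{Products of endomorphisms}

Let $(A_e)_{e\in E}$ be a finite family of endomorphisms of a finitely generated $R$-module $V$. For a word $w=e_1\cdots e_n$ put $A_w=A_{e_n}\cdots A_{e_1}$.

\begin{lemma}\label{shirshov}
There is a finite set $W$ of nonempty words such that $A_w$ is not nilpotent for $w\in W$, and such that the following holds. If $\omega$ is an additive real function on words that is positive on $W$, then there are $\epsilon,c>0$ with $\omega(w)\ge\epsilon|w|-c$ whenever $A_w\ne0$.
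\end{lemma}

\begin{proof}
The ring $\textup{End}(V)$ is a quotient of a subring of a matrix ring over $R$, so it satisfies a standard polynomial identity. This identity is multilinear. Shirshov's height theorem \cite{DF} therefore gives an integer $n$ with the following property. Every $A_w$ is a linear combination of operators $A_{w'}$, where $w'$ is a rearrangement of the letters of $w$, and $w'=w_1^{k_1}\cdots w_n^{k_n}$ with $|w_i|\le n$.

Let $W$ consist of the nonempty words of length at most $n$ whose operators are not nilpotent. If $A_w\neq0$, then $A_{w'}\ne0$ for some such $w'$. In this word the exponents of the nonempty $w_i\notin W$ are uniformly bounded. As $\omega(w)=\omega(w')$ and $|w|=|w'|$, the lemma follows.
\end{proof}

\section{The quotient by a subgroup of type $\FP_\infty$}

Let $N\le G$ be commensurated and of type $\FP_\infty(R)$. Let $Y$ be the coset graph and $\pi:G\to Y$ the projection, which is $1$-Lipschitz. We assume that $Y$ is not hyperbolic and derive a contradiction.

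We first define transport along paths in $Y$. Let $P$ be a resolution of $R$ by finitely generated free $RN$-modules. For a coset $y=gN$, let $P^y=g\otimes P\subset RG\otimes_{RN}P$. This is a free resolution over the stabilizer $G_y$, and its basis elements are located in $y$. For an oriented edge $e=(y,y')$, choose an augmentation-preserving chain map $T_e:P^y\to P^{y'}$ that is equivariant under $G_y\cap G_{y'}$. This subgroup has finite index in $G_y$, so $T_e$ is bounded.

There are finitely many $G$-orbits of oriented edges, so we may take all the $T_e$ to be translates of finitely many maps. Then there is a constant $L\ge1$ such that every $T_e$ moves basis elements of degree at most $D+1$ by at most $L$.

Let $\gamma$ be a closed edge path based at the vertex $N$. Composing the maps $T_e$ along $\gamma$ gives a chain map $F_\gamma:P\to P$. It is equivariant under a subgroup $N'$ of finite index in $N$, and $P$ is also a finitely generated free resolution over $RN'$. Hence
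$$F_\gamma=1-\partial H_\gamma-H_\gamma\partial$$
with $H_\gamma$ equivariant under $N'$, and therefore bounded. The bound for $H_\gamma$ depends on $\gamma$, but $L$ does not.

\begin{defn}
Let $\gamma:\Z/\ell\to Y$ be a cycle. A \emph{lift} of $\gamma$ is a finite sequence $x_0,\dots,x_m$ in $G$ such that $d(x_j,x_{j+1})\le L$ and $\pi(x_j)=\gamma(a+j)$ for some fixed $a$. Two lifts are \emph{$M$-parallel} if their initial points are within distance $M$ and so are their terminal points. They are \emph{$M$-antiparallel} if this holds after reversing one of them.
\end{defn}

In degrees at most $D+1$, a basis element is joined by a lift of $\gamma$ to each element in the support of its image under $F_\gamma^n$.

\begin{lemma}\label{two}
There are cycles $\gamma_1,\gamma_2$ through the vertex $N$ whose lifts are quasi-geodesics with uniform constants, and which have the following property. For every $M$ there is a bound on the lengths of
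\begin{enumerate}
\item two $M$-antiparallel lifts, each of which is a lift of $\gamma_1$ or of $\gamma_2$;
\item two $M$-parallel lifts, one of $\gamma_1$ and one of $\gamma_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem \ref{cycles} and vertex transitivity, there are arbitrarily long $18$-bi-Lipschitz cycles through $N$. A lift of such a cycle of length $\ell$ satisfies
$$|i-j|/18\le d(x_i,x_j)\le L|i-j|\qquad\text{for }|i-j|\le\ell/2.$$
By (Q2) there are $\lambda$ and $\ell_0$ such that all these lifts are $\lambda$-quasi-geodesics when $\ell\ge\ell_0$.

By (Q1) and thinness of quadrilaterals, there are constants $\mu$ and $n>36\mu$ with the following property. Suppose that two $\lambda$-quasi-geodesics have $M$-close endpoints. Outside neighbourhoods of the ends, whose size depends on $M$, each lies within $\mu$ of the other. Moreover, this correspondence respects the order of points that are $n$ steps apart. The constants $\mu$ and $n$ depend neither on $M$ nor on the cycles. Choose $\gamma_1,\gamma_2$ of lengths
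$$\ell_1>\ell_0+n+\lambda(Ln+2\mu+\lambda)+36\mu,\qquad \ell_2>36(\ell_1+2\mu)+2.$$

Suppose that a very long lift of $\gamma_2$ is $M$-parallel or $M$-antiparallel to a lift of $\gamma_1$. Its middle part projects into the $\mu$-neighbourhood of $\gamma_1$, which has diameter at most $\ell_1+2\mu$. But any $\lfloor\ell_2/2\rfloor$ consecutive steps project to a set of larger diameter. This is a contradiction.

It remains to consider very long $M$-antiparallel lifts $(x_j)$ and $(x'_j)$ of the same cycle, of length $\ell\ge\ell_1$. We find points $x_j,x_{j+n}$ within $\mu$ of points $x'_{j'},x'_{j'-n'}$ respectively, where $0<n'\le\lambda(Ln+2\mu+\lambda)$. Points of the cycle that are $\mu$-close in $Y$ are $18\mu$-close along the cycle. So $n+n'$ is congruent modulo $\ell$ to an integer of absolute value at most $36\mu$. This is impossible, since $36\mu<n+n'<\ell-36\mu$.
\end{proof}

From now on a \emph{lift of type $i$} means a lift of $\gamma_i$.

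\begin{defn}
A \emph{$c$-path} starts at $1\in G$ and consists of at most $c$ lifts of types $1$ and $2$. These are separated, preceded and followed by jumps of length at most $c$. It has \emph{pattern $(i,k)$} if its lifts can be grouped into $k$ consecutive blocks, possibly empty, whose types alternate starting with $i$.
\end{defn}

\begin{lemma}\label{broken}
For every $c$ there is $c'$ such that the following hold.
\begin{enumerate}
\item Every $c$-path is a $c'$-quasi-geodesic.
\item Let $k\ge1$. If $x$ is the endpoint of $c$-paths of both patterns $(1,k)$ and $(2,k)$, then it is the endpoint of a $c'$-path of pattern $(1,k-1)$ or $(2,k-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) we induct on the number of lifts, treating all bounds on the jumps at once. A large Gromov product at a joint would produce long antiparallel pieces of two consecutive lifts. So these products are bounded, by Lemma \ref{two}(1). If all the lifts are long enough, then (Q3) applies. Otherwise we absorb a short lift into a jump and use the inductive hypothesis.

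For (2), the two paths fellow travel, by (1) and (Q1). Suppose that both first blocks are very long. Each is made of at most $c$ lifts. So a long piece of a lift of type $1$ is $M$-parallel to a piece of a lift of type $2$, where $M$ depends only on $c$. This contradicts Lemma \ref{two}(2). Hence one of the first blocks has bounded length, and we absorb it into the initial jump.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $M^i_k$ be the complex of possibly infinite chains in $P$ with the following property: for some $c$, every basis element in the support is located at the endpoint of a $c$-path of pattern $(i,k)$. This is a complex because $\partial$ is bounded. Put $E_k=M_k^1+M_k^2$. Then $E_0=P$.

We claim that $H_j(M_k^i)=0$ for $k\ge1$ and $j\le D+1$. Let $\gamma$ be the cycle belonging to the last block of the pattern, and consider
$$h=\sum_{n\ge0}H_\gamma F_\gamma^n.$$
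Each term extends a $c$-path by one lift of $\gamma$ and a bounded jump, which does not change the pattern. By Lemma \ref{broken}(1), the length of the extended path is bounded in terms of its endpoint. So, for a given chain $z\in M^i_k$, only finitely many pairs consisting of an exponent $n$ and a basis element in the support of $z$ contribute to any one coefficient of $hz$. The same holds for $\sum_nF_\gamma^nz$. Thus $h$ is defined on $M_k^i$ in degrees at most $D+1$, and there $\partial h+h\partial=1$. This proves the claim.

A path of either pattern $(1,k-1)$ or $(2,k-1)$ has both patterns $(1,k)$ and $(2,k)$. Together with Lemma \ref{broken}(2), this gives $M_k^1\cap M_k^2=E_{k-1}$. We obtain exact sequences
$$0\to E_{k-1}\to M_k^1\oplus M_k^2\to E_k\to0.$$
By the claim, $H_k(E_k)\cong H_{k-1}(E_{k-1})$ for $1\le k\le D+1$. Therefore
$$H_{D+1}(E_{D+1})\cong H_0(P)=R\ne0.$$

On the other hand, $P$ is finitely generated in each degree. So $E_{D+1}=\mathcal M\otimes_{RN}P$ for a module $\mathcal M$ as in Lemma \ref{dim}. That lemma gives $H_{D+1}(E_{D+1})=H_{D+1}(N;\mathcal M)=0$, a contradiction.
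\end{proof}

\begin{proof}[Proof of Corollary \ref{corA}]
Part (1) is immediate. Part (2) holds because hyperbolic groups have solvable word problem. In (3), the image of $\pi_1(M)$ has finite index in $\pi_1(B)$. The kernel is the fundamental group of a component of the fibre, which is compact and aspherical. So Theorem \ref{A} applies.
\end{proof}

\section{The cone of a fibration}

In this section $R$ is Noetherian. Fix $\psi\in\Sigma^\infty(G;R)$, a flow raising it, and the contraction $h$ of its Novikov complex $\hC$ given by \eqref{contraction}. We shall determine which characters are raised by a common flow with $\psi$.

For $U\subset G$, let $\hC(U)$ be the quotient of $\hC$ by the subcomplex of chains supported on simplices with no vertex in $U$. Let $\hH(U)$ be its homology, summed over all degrees. A class in $\hH(U)$ is represented by a Novikov chain whose boundary does not meet $U$. An inclusion $U'\subset U$ gives a restriction map $\hH(U)\to\hH(U')$, and each $g\in G$ gives an isomorphism $\hH(U)\to\hH(gU)$. None of this depends on the choice of flow.

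We apply this to shadows and half-spaces. Put $\kappa=\delta+1$ and
$$B_t(y)=\{x\mid(x|y)\ge t\},\qquad U(a,b)=\{x\mid d(x,b)<d(x,a)\}.$$
By \eqref{proj}, the distance $d(x,y_t)$ exceeds $|x|-(x|y)+|t-(x|y)|$ by an amount between $0$ and $2\delta$. It follows that
\begin{equation}\label{sandwich}
B_{t+2\kappa}(y)\subset U(y_t,y_{t+2\kappa})\subset B_t(y)\qquad(0\le t\le|y|-2\kappa).
\end{equation}

\begin{defn}
A \emph{state} is an element $a\in G$ with $|a|=2\kappa$. We write $U_a=U(1,a)$. A \emph{step} $e$ is a geodesic $1=y_0,\dots,y_{5\kappa}=y$. It goes from the state $a=y_{2\kappa}$ to the state $a'=y_{3\kappa}^{-1}y_{5\kappa}$, and has \emph{label} $g_e=y_{3\kappa}$.
\end{defn}

There are finitely many states and steps. For a step as above, \eqref{sandwich} gives
$$g_eU_{a'}\subset B_{3\kappa}(y)\subsetneq B_{2\kappa}(y)\subset U_a.$$
If $x\notin U_a$ and $x'\in g_eU_{a'}$, then $(x|y)<2\kappa$ and $(x'|y)\ge3\kappa$. So $(x|x')\le2\kappa+\delta$ by \eqref{hyp}. With (Q1) this gives the following.
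\begin{itemize}
\item[($*$)] A quasi-geodesic from outside $U_a$ to $g_eU_{a'}$ passes within a distance of $1$ that depends only on its constants.
\end{itemize}

Let $A_e:\hH(U_a)\to\hH(U_{a'})$ be restriction to $g_eU_{a'}$ followed by translation by $g_e^{-1}$. Extend it by zero to an endomorphism of $\bigoplus_a\hH(U_a)$. For a word $w$ in the steps, let $g_w$ be the product of the labels. If $w$ is a path from $a$ to $a'$, then $A_w$ is the restriction $\hH(U_a)\to\hH(g_wU_{a'})$ followed by $g_w^{-1}$. If $w$ is not a path, then $A_w=0$.

\begin{lemma}\label{finite}
The image of each $A_e$ is a finitely generated $R$-module.
\end{lemma}

\begin{proof}
Write $U=U_a$ and $U'=g_eU_{a'}$. Let $z$ represent a class in $\hH(U)$. Since $z=\partial hz+h\partial z$, the restriction of this class to $U'$ is represented by $h\partial z$.

Each contribution to $h\partial z$ on $U'$ comes from a track that starts outside $U$ and ends near $U'$. By ($*$), all such tracks visit a finite set $\mathcal B$ of simplices that does not depend on $z$. Cut each track at its first visit. If $p$ denotes the projection onto the span of $\mathcal B$, we obtain
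$$h\partial z=hz'\ \text{ in }\hC(U'),\qquad\text{where } z'=\sum_{n\ge0}p\,(F(1-p))^n\partial z.$$
The chain $z'$ lies in the span of $\mathcal B$. So the image of $A_e$ is isomorphic to a subquotient of this finitely generated module.
\end{proof}

Let $V$ be the sum of the images of the $A_e$. It is finitely generated and invariant under all the $A_e$. Let $W$ be the set of words that Lemma \ref{shirshov} provides for $V$, and put
$$\mathcal K_\psi=\{\phi\in\textup{Hom}(G,\R)\mid\phi(g_w)>0\text{ for all }w\in W\}.$$

\begin{lemma}\label{necessary}
If some flow raises both $\psi$ and $\phi$, then $\phi\in\mathcal K_\psi$. In particular $\psi\in\mathcal K_\psi$.
\end{lemma}

\begin{proof}
Let $w\in W$ and $g=g_w$. Since $A_w$ is not nilpotent, $w$ is a closed path at some state $a$. Writing $U=U_a$, the restriction $\hH(U)\to\hH(g^nU)$ is nonzero for every $n$. Also $gU\subsetneq U$, so $g$ has infinite order.

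Use the given flow to define the contraction. As in Lemma \ref{finite}, for each $n\ge2$ there is a track that starts outside $U$ and ends near $g^nU$. Take its sequence of locations and append a nearby point of $g^nU$. Split this sequence at its first entry into $g^{n-1}U$. By ($*$), it passes within bounded distance of $1$ before that entry, and within bounded distance of $g^{n-1}$ afterwards.

The track moves at bounded speed, and $\phi$ increases by at least one at each step. So $\phi(g^{n-1})\ge\epsilon|g^{n-1}|-c$ for constants $\epsilon,c>0$ independent of $n$. Hence $\phi(g)>0$.
\end{proof}

We now prove the converse. Fix a finite set $\Phi\subset\mathcal K_\psi$ that contains $\psi$.

\begin{lemma}\label{window}
There are $\epsilon_0,c_0>0$ with the following property. Let $0\le s\le t\le|y|$ be integers. If the restriction $\hH(B_s(y))\to\hH(B_t(y))$ is nonzero, then
$$\phi(y_t)-\phi(y_s)\ge\epsilon_0(t-s)-c_0\qquad\text{for all }\phi\in\Phi.$$
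\end{lemma}

\begin{proof}
By enlarging $c_0$, we may assume that $t-s\ge5\kappa$. Let $n$ be maximal with $s+3\kappa n+2\kappa\le t$. The subsegments of length $5\kappa$ starting at times $s,s+3\kappa,\dots,s+3\kappa(n-1)$ are translates of steps $e_1,\dots,e_n$. The product of their labels is $y_s^{-1}y_{s+3\kappa n}$.

By \eqref{sandwich}, the given restriction factors through a translate of $A_{e_1\cdots e_n}$. So $A_{e_2\cdots e_n}$ is nonzero on $V$. Apply Lemma \ref{shirshov} with $\omega(w)=\phi(g_w)$ for each $\phi\in\Phi$.
\end{proof}

For $0<\epsilon\le\epsilon_0$ consider the function
$$f(x)=\max_{\phi\in\Phi}\big(\epsilon|x|-\phi(x)\big).$$
It measures the failure of the characters in $\Phi$ to grow between $1$ and $x$. Let $\Lambda\geq1$ be a Lipschitz constant for $f$. Choose a geodesic from $1$ to each $y\in G$. For $0\le\lambda\le f(y)$, let $t_\lambda(y)$ be the first time $t$ with $f(y_t)\ge\lambda$, and put
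$$B^\lambda(y)=B_{t_\lambda(y)}(y).$$
These sets decrease as $\lambda$ increases, and they all contain $y$. The next lemma says that local homology dies in the directions where $f$ becomes large.

\begin{lemma}\label{cech}
There is a constant $c_1$ with the following property. Let $\lambda\ge0$, and let $Z\subset G$ be a finite set on which $f\ge\lambda+c_1$. Then the restriction
$$\hH\Big(\bigcup_{y\in Z}B^\lambda(y)\Big)\to\hH(Z)$$
is zero.
\end{lemma}

\begin{proof}
Fix $c>c_0+\Lambda(r+6\delta)$ and put $c_1=2c(D+1)$. We first establish two facts, for all levels $\nu$ at which the sets involved are defined.

\emph{(a) The restriction $\hH(B^\nu(y))\to\hH(B^{\nu+c}(y))$ is zero.}
Let $s=t_\nu(y)$ and $t=t_{\nu+c}(y)$. Then $f(y_s)\le\nu+\Lambda$ and $f(y_t)\ge\nu+c$. The character attaining the maximum at $y_t$ satisfies
$$\phi(y_t)-\phi(y_s)\le\epsilon(t-s)-(c-\Lambda)<\epsilon_0(t-s)-c_0.$$
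So Lemma \ref{window} applies.

\emph{(b) If a simplex meets both $B^{\nu+c}(y)$ and $B^{\nu+c}(y')$, then $B^{\nu+c}(y')\subset B^\nu(y)$.}
Let $m$ be the smaller of $t_{\nu+c}(y)$ and $t_{\nu+c}(y')$, and let $m'=m-r-2\delta$. Note that $m\ge c/\Lambda$, so $m'\ge0$. By \eqref{hyp} we have $(y|y')\ge m-r-\delta$, and hence $B^{\nu+c}(y')\subset B_{m'}(y)$. The point $y_{m'}$ is within $r+6\delta$ of both $y_m$ and $y'_m$. At one of these two points $f\ge\nu+c$. So $f(y_{m'})\ge\nu$, and therefore $t_\nu(y)\le m'$. This proves (b).

For a nonempty $S\subset Z$, let $\hC^\nu(S)$ be the quotient of $\hC$ obtained by keeping only the simplices that meet $B^\nu(y)$ for every $y\in S$. These complexes form a \v Cech double complex, in which $S$ has \v Cech degree $|S|-1$. Over each simplex of $X$ that meets $\bigcup_yB^\nu(y)$, the \v Cech differential is that of a full simplex. So the total homology is $\hH(\bigcup_yB^\nu(y))$. Filtering by \v Cech degree gives a spectral sequence whose first page consists of the homology groups of the $\hC^\nu(S)$.

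Restriction from level $\nu$ to level $\nu+2c$ is zero on this page. To see this, suppose that $\hC^{\nu+2c}(S)\ne0$ and pick $y'\in S$. By (b), $B^{\nu+c}(y')\subset B^\nu(y)$ for all $y\in S$. So the restriction factors as
$$\hC^\nu(S)\to\hC(B^{\nu+c}(y'))\to\hC(B^{\nu+2c}(y'))\to\hC^{\nu+2c}(S).$$
The middle map is zero on homology, by (a).

It follows that each such restriction raises the filtration on the total homology by one. Chains have degree at most $D$, so in nonnegative total degrees there are no terms of \v Cech degree greater than $D$. A composite of $D+1$ such restrictions is therefore zero. Since $Z\subset\bigcup_yB^{\lambda+c_1}(y)$, the lemma follows.
\end{proof}

\begin{lemma}\label{sufficient}
Some flow raises every character in $\Phi$.
\end{lemma}

\begin{proof}
We build the flow one skeleton at a time. Suppose that $H'$ is a bounded map of degree one defined on $C_{<k}$, and that $F'=1-\partial H'-H'\partial$ raises all of $\Phi$ on $C_{<k}$. For $k=0$ this is vacuous. On $C_{<k}$ the series $h'=\sum_nH'F'^n$ takes values in $\hC$ and satisfies $\partial h'+h'\partial=1$.

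Let $\sigma$ be a $k$-simplex. We translate so that $v(\sigma)=1$. All the constants below are independent of $\sigma$. The chain
$$z=\sigma-h'\partial\sigma$$
is a Novikov cycle. Each vertex $x$ in its support lies near $1$ or near the end of a track of $F'$ that starts near $1$. Such a track is a quasi-geodesic, and every $\phi\in\Phi$ grows linearly along it. By (Q1), we can choose $\epsilon\le\epsilon_0$ in the definition of $f$, and a constant $c_2\ge0$, such that
\begin{equation}\label{good}
f(x_t)\le c_2\qquad\text{for all such $x$ and all }t\le|x|.
\end{equation}

Put $\lambda=c_2+4\delta\Lambda+1$. If $x\in B^\lambda(y)$, then $d(x_t,y_t)\le4\delta$ at $t=t_\lambda(y)$, and so $f(x_t)>c_2$. Thus $z$ meets none of the sets $B^\lambda(y)$.

Choose an integer $n$ with $\epsilon n\ge\lambda+c_1+1$, and let
$$Z=\{y\mid n<|y|\le n+r,\ \phi(y)<1\text{ for some }\phi\in\Phi\}.$$
This set is finite, and $f\ge\lambda+c_1$ on it. The Novikov chain $hz$ has boundary $z$, so it represents a class in $\hH(\bigcup_{y\in Z}B^\lambda(y))$. By Lemma \ref{cech}, we can change it by a boundary to obtain a Novikov chain $b$ that satisfies $\partial b=z$ and does not meet $Z$.

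Let $b_\sigma$ be the finite part of $b$ carried by the simplices that have a vertex $x$ with $|x|\le n$. Every vertex in the support of
$$z-\partial b_\sigma=\partial(b-b_\sigma)$$
has length greater than $n$. We claim that every $\phi\in\Phi$ is at least $1$ at each such vertex. For a vertex in the support of $z$, this follows from \eqref{good}. A vertex in the support of $\partial b_\sigma$ has length at most $n+r$ and is not in $Z$, so the claim holds there too.

Now define $H''=\sum_{j<m}H'F'^j$ on $C_{<k}$, where $m\ge1$ is to be chosen, and put $H''\sigma=b_\sigma$. This is a bounded map on $C_{\le k}$. The associated map $F''=1-\partial H''-H''\partial$ equals $F'^m$ on $C_{<k}$, and
$$F''\sigma=(z-\partial b_\sigma)+h'F'^m\partial\sigma.$$
For $m$ large, independently of $\sigma$, every $\phi\in\Phi$ is at least $1$ on the support of the second term. So $F''$ raises all of $\Phi$ on $C_{\le k}$. The induction ends at $k=D$.
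\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Call two characters \emph{related} if some flow raises both. By Lemma \ref{criterion}, this is a reflexive and symmetric relation on $\Sigma^\infty(G;R)$. By Lemmas \ref{necessary} and \ref{sufficient}, the characters related to $\psi$ are exactly those in $\mathcal K_\psi$, and any two of them are related to each other. So we have an equivalence relation whose classes are the sets $\mathcal K_\psi$. These sets are open and convex, so they are the connected components.

Each $\mathcal K_\psi$ is defined by the finitely many elements $g_w$ with $w\in W$. The set $W$ is not empty, for otherwise some flow would raise the zero character. This is impossible, because a flow preserves the augmentation and so sends each vertex to a nonzero chain.

For the last assertion, $\Sigma^\infty(G;R)\cap-\Sigma^\infty(G;R)$ is the disjoint union of the sets $\mathcal C\cap-\mathcal C'$, where $\mathcal C$ and $\mathcal C'$ range over the components.
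\end{proof}

\section{Concluding remarks}

Both proofs end with an argument whose length is governed by the dimension of the Rips complex. Some dependence on dimension is unavoidable, since the examples of \cite{LP2} contradict both theorems if $\infty$ is replaced by any fixed $n$. If $G$ is torsion free of cohomological dimension $n$, then its subgroups of type $\FP_n$ are of type $\FP_\infty$. So every normal subgroup of $G$ with non-hyperbolic quotient fails to be of type $\FP_n$. For $n=2$, the groups of Theorem \ref{rips} show that this is sharp.

Theorem \ref{A} leaves open which hyperbolic groups occur as quotients when the kernel is infinite. We do not know of an example with one-ended quotient. For surface kernels and surface quotients, this is the question of whether a surface bundle over a surface can have hyperbolic fundamental group.

Theorem \ref{B} falls short of the three-dimensional picture in two respects. We have not shown that the number of cones is finite. The theorem is also homological: we do not know whether the homotopical invariant $\Sigma^\infty(G)$, which in addition detects finite presentability of kernels, has convex polyhedral components.

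\end{document}
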